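\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate,hyperref}

\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\opt}{opt}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Halve}{\textsc{Halve}}
\newcommand{\Bottleneck}{\textsc{Bottleneck}}
\newcommand{\Split}{\textsc{Split}}
\newcommand{\Merge}{\textsc{Merge}}
\newcommand{\Repair}{\textsc{Repair}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title{Subquadratic Exact Algorithms for Geometric Partial Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minimum-cost matchings of size $k$ between two planar point sets of size at most $n$, where matching $a$ to $b$ costs $\norm{a-b}_p^q$. For arbitrary real coordinates, the fastest known exact algorithms take time quadratic in $k$, even when $k=n$.

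We give a randomized exact algorithm with expected running time $O(n\polylog n)+k^{7/4+o(1)}$ for Euclidean, squared Euclidean, and $L_1$ costs. For every $p$ and $q$, it can be implemented with $O(n+k^{15/8+o(1)})$ operations on a dynamic closest-pair data structure. Neither bound depends on the spread or the bit length of the input. The algorithm is based on cost scaling, and skips many scales at a time by guessing an optimal dual solution and repairing the guess locally. The same method solves the assignment problem for any real $n\times n$ matrix in $n^{11/4+o(1)}$ expected time. For the three costs above we also compute a $(1+\eps)$-approximation in $O(n\polylog n)+k^{1+o(1)}\log\eps^{-1}$ expected time.
\end{abstract}

\section{Introduction}

Let $A$ and $B$ be sets of at most $n$ points each in the plane, and fix positive integers $p$ and $q$. An edge $(a,b)\in A\times B$ has cost $c(a,b)=\norm{a-b}_p^q$. A \emph{matching} is a set $M$ of pairwise disjoint edges, and $c(M)$ is their total cost. Given $k\le\min\{|A|,|B|\}$, the \emph{geometric partial matching problem} is to find a cheapest matching with $k$ edges. We call the cost \emph{standard} if $(p,q)$ is $(2,1)$, $(2,2)$, or $(1,1)$.

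We work in the real RAM with square roots and random bits, without the floor function, and assume that a cost can be evaluated in constant time. A dynamic \emph{bichromatic closest pair} (BCP) structure stores weighted sets $P\subseteq A$ and $Q\subseteq B$ under insertions and deletions. It reports a pair in $P\times Q$ minimizing the cost plus the two weights. We write $\Phi=\Phi(n)\ge\log n$ for its expected amortized time per operation. For standard costs, $\Phi=\polylog n$~\cite{Vai89,KMRSS20}.

\paragraph{Related work.}
The Hungarian algorithm~\cite{Kuhn55} finds a minimum-cost perfect matching for any real $n\times n$ cost matrix in $O(n^3)$ time. Integral costs admit faster algorithms, by cost scaling~\cite{GT89} or by almost-linear-time minimum-cost flow~\cite{CKLPPS22,BCKLPPSS23}, but their running times grow with the bit length. For real costs, the classical bound has been beaten for the special case of shortest paths with negative lengths~\cite{Fin24,HLLZ26}. We know of no polynomial improvement for the assignment problem itself.

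In the plane, the Hungarian algorithm runs in $O(n^2\Phi)$ time~\cite{Vai89,AES99,KMRSS20}. The work closest to ours is by Agarwal, Chang, and Xiao~\cite{ACX19}. They solve the partial matching problem exactly in $O((n+k^2)\Phi)$ time, and within a factor $1+\eps$ in $O((n+k^{3/2})\Phi\polylog n\log\eps^{-1})$ time. (They state both bounds for all $p$ and $q$ with $\Phi=\polylog n$; we keep $\Phi$ explicit.)

Subquadratic exact algorithms are known for restricted inputs. Sharathkumar~\cite{Sha13} handles Euclidean costs on the grid $[\Delta]^2$ in roughly $n^{3/2}\log\Delta$ time, and Park and Oh~\cite{PO26} extend this to many-to-many matching. Gattani et al.~\cite{GRS23} obtain roughly $n^{7/4}\log\Delta$ time for two samples from one distribution, where $\Delta$ is the spread. Raghvendra et al.~\cite{RSS25} treat instances arising from server problems. They describe exact matching with subquadratically many nearest-neighbor operations as a major open problem, even for bounded spread.

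Approximation schemes with running time polynomial in $\eps^{-1}$ are known for $q=1$~\cite{SA12m,ACRX22} and for squared Euclidean costs~\cite{LR21}. With logarithmic dependence on $\eps^{-1}$, the best exponent we know of for Euclidean or squared Euclidean costs is $3/2$~\cite{SA12,ACX19}.

\paragraph{Our results.}
Our main result is an exact algorithm that is subquadratic on every input. All our algorithms are Las Vegas.

\begin{theorem}\label{thm:exact}
Let $A$ and $B$ be sets of at most $n$ points in the plane with arbitrary real coordinates. A minimum-cost matching of size $k$ between $A$ and $B$ can be computed in expected time
\begin{enumerate}[(i)]\itemsep0pt
\item $O(n\polylog n)+k^{7/4+o(1)}$ for standard costs, and
\item $O\bigl((n+k^{15/8+o(1)})\,\Phi\bigr)$ for all $p$ and $q$.
\end{enumerate}
\end{theorem}

Part (ii) improves the exact bound of~\cite{ACX19} for every cost function, using the same data structure. Its proof uses no geometry, so it also settles the problem from~\cite{RSS25} mentioned above.

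The obstacle to using cost scaling is that real costs can occupy very many scales. In Section~\ref{sec:exact} we guess an optimal dual solution from a random shortest-path tree of the edges that are still nearly tight. A guess that is wrong at only $K$ nodes can be repaired in about $K^2\Phi$ time plus a few bottleneck matching computations, however many scales its errors span. After the repair, a few scaling steps eliminate the edges that made the guess wrong, and we show that this can happen only a limited number of times. Since the method is combinatorial, it also applies to arbitrary matrices.

\begin{corollary}\label{cor:matrix}
The assignment problem for an $n\times n$ matrix of arbitrary real costs can be solved in $n^{11/4+o(1)}$ expected time.
\end{corollary}

The better exponent in Theorem~\ref{thm:exact}(i) comes from Section~\ref{sec:plane}, where we perform one scaling step in almost-linear time. The point is that in the plane the reduced costs under \emph{any} feasible dual solution are approximated, within a constant factor, by a small network. This also gives an approximation algorithm whose dependence on $k$ is optimal up to the $o(1)$ term.

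\begin{theorem}\label{thm:approx}
For standard costs and $0<\eps\le1/2$, a matching of size $k$ with cost at most $1+\eps$ times the minimum can be computed in $O(n\polylog n)+k^{1+o(1)}\log\eps^{-1}$ expected time.
\end{theorem}

For squared Euclidean costs on $[\Delta]^2$, taking $\eps=1/(2k\Delta^2)$ gives an exact algorithm with running time $O(n\polylog n)+k^{1+o(1)}\log\Delta$. One would like an exact $k^{1+o(1)}$ bound for arbitrary real coordinates as well. We do not achieve this, and we do not address the transportation problem studied in~\cite{ACX19}.

Several of our ingredients have precedents. Discarding edges of large reduced cost goes back to Tardos~\cite{Tar85}. Removing a separator and restoring it by augmentations is due to Lipton and Tarjan~\cite{LT80}, and Sharathkumar~\cite{Sha13} combined this with scaling. We also use ball growing~\cite{Awe85} and random weights in the spirit of exponential shifts~\cite{MPX13}. Our repair procedure borrows the idea of letting nodes absorb flow from local flow algorithms~\cite{SW19,FNYSY20}. Matching from predicted duals was studied in~\cite{DILMV21}, with the error measured in the $\ell_1$ norm rather than by the number of wrong coordinates.

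\section{From partial matching to perfect matching}\label{sec:prelim}

In this section we reduce the problem to perfect matching on $O(k\log 2k)$ nodes and introduce the two subroutines on which our algorithms are built.

\paragraph{Discarding points.}
The bound in the next lemma parallels a bound of Asinowski et al.~\cite{AKM16} on Pareto optimal matchings.

\begin{lemma}\label{lem:kernel}
In $O(n\Phi)$ time one can mark $O(k\log 2k)$ points that include all endpoints of some minimum-cost matching of size $k$.
\end{lemma}

\begin{proof}
Mark both endpoints of a cheapest edge between unmarked points, and repeat this $2k$ times or until one side is exhausted. Let $C$ be the set marked so far. Then perform $\lfloor\log_2k\rfloor+1$ sweeps. In a sweep, each point of $C$ in turn marks its cheapest unmarked neighbor, if it has one. Each mark takes $O(1)$ BCP operations.

Number the points in the order of marking, with unmarked points last. Let $M^*$ be an optimal matching whose endpoints have the smallest sum of numbers. Every edge of $M^*$ meets $C$. Otherwise there would be $2k$ greedy edges that are no more expensive than it. One of them would avoid the other $k-1$ edges of $M^*$, and an exchange would lower the sum.

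Let $U$ be the set of endpoints of $M^*$ that are unmarked at the start of a sweep. Then $|U|\le k$, and each $u\in U$ has its partner $v$ in $C$. When $v$ moves, either $u$ is already marked, or $v$ marks a point $u'$ that is no more expensive than $u$. In the latter case $u'\in U$, since otherwise replacing $u$ by $u'$ would lower the sum. If $j$ points of $U$ are marked during the sweep, each case occurs at most $j$ times, so $j\ge|U|/2$. Hence $U$ is empty after the last sweep.
\end{proof}

Let $A'$ and $B'$ be the marked points. Add $|B'|-k$ dummy nodes to $A'$ and $|A'|-k$ dummy nodes to $B'$, and give cost $0$ to every edge with a dummy endpoint. A perfect matching has at least $k$ edges between real points, and every matching of size $k$ extends to a perfect matching of the same cost. As costs are nonnegative, it suffices to solve the perfect matching problem, exactly or approximately. A BCP structure accommodates the dummy nodes with a few extra heaps.

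\paragraph{Instances and states.}
From now on, an \emph{instance} of size $m$ is a complete bipartite graph with sides $A$ and $B$ of $m$ nodes each, and $\opt$ is the minimum cost of a perfect matching. A \emph{potential} is a function $\pi:A\cup B\to\mathbb R$. It defines \emph{reduced costs} and a \emph{dual value},
\[
c_\pi(a,b)=c(a,b)-\pi(a)+\pi(b),\qquad D(\pi)=\sum_{a\in A}\pi(a)-\sum_{b\in B}\pi(b),
\]
so that $c_\pi(M)=c(M)-D(\pi)$ for every perfect matching $M$. The potential is \emph{feasible} if $c_\pi\ge0$, in which case $D(\pi)\le\opt$. It is \emph{optimal} if also $D(\pi)=\opt$. An edge of reduced cost $0$ is \emph{tight}.

A \emph{state} is a perfect matching $M$ together with a feasible potential $\pi$, and its \emph{gap} is $c_\pi(M)$. The gap is zero exactly when $M$ and $\pi$ are both optimal. The \emph{deficiency} of a matching is the number of nodes of $A$ that it leaves unmatched.

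We call $O(m\Phi)$ time a \emph{pass}. By keeping the unvisited nodes in a BCP structure, each of the following takes one pass~\cite{Vai89,EIK01,ACX19}:
\begin{itemize}\itemsep0pt
\item a graph search on the edges whose reduced cost is below a threshold;
\item Dijkstra's algorithm on reduced costs, for either the sum or the maximum along a path;
\item a \emph{Hungarian search}, which enlarges a matching of tight edges by one edge while keeping the potential feasible;
\item extending a feasible potential to additional nodes.
\end{itemize}

\paragraph{Two subroutines.}
Let $R(m)\ge m\Phi$ bound the expected time of the following operations, where $\kappa\ge1$ is a constant.
\begin{description}
\item[\Halve.] Given a state of gap $\theta$, return a state of gap at most $\theta/2$.
\item[\Bottleneck.] Given a feasible $\pi$ and an integer $0\le d<m$, return a matching of deficiency at most $d$. With probability at least $1-1/m$, its largest reduced cost must be at most $\kappa$ times the least possible.
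\end{description}
The following implementation adapts standard scaling arguments~\cite{GT89,GoT90,SA12}. We include it because we need it for real costs.

\begin{lemma}\label{lem:generic}
For any costs, $R(m)=O(m^{3/2}\Phi\log m)$.
\end{lemma}

\begin{proof}
For \Halve, let $\pi_0$ be the given potential, assume $\theta>0$, and put $\eta=\theta/(4m)$. We maintain a feasible $\pi$, initially $\pi_0$, and a matching $N$, initially empty, whose edges have reduced cost less than $2\eta$. An edge $(a,b)\notin N$ gives an \emph{eligible} arc $a\to b$ if $c_\pi(a,b)<\eta$. An edge $(a,b)\in N$ gives an eligible arc $b\to a$ if $c_\pi(a,b)\ge\eta$.

A phase first augments $N$ along a maximal set of disjoint eligible augmenting paths, found by depth-first search. It then raises $\pi$ by $\eta$ on the set $X$ of nodes reachable by eligible arcs from the unmatched nodes of $A$. This takes one pass. The newly matched edges are ineligible, so by maximality $X$ contains no unmatched node of $B$. A reduced cost decreases only on an ineligible edge outside $N$, and within $N$ it increases only on an ineligible edge. The invariants are therefore preserved.

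Suppose that $N$ has deficiency $f$ after $r$ phases. Its unmatched nodes in $A$ have risen by $r\eta$, and those in $B$ have not moved. Hence
\[
4m\eta\ \ge\ D(\pi)-D(\pi_0)\ =\ fr\eta+\sum_{e\in N}\bigl(c_{\pi_0}(e)-c_\pi(e)\bigr)\ \ge\ fr\eta-2m\eta .
\]
So $f\le6\sqrt m$ after $\lceil\sqrt m\rceil$ phases. Temporarily lower the costs of the edges of $N$ to make them tight, keeping these edges in a separate heap, and finish with $f$ Hungarian searches. Under the true costs, the result is a state of gap at most $2\eta m=\theta/2$.

For \Bottleneck, a maximum matching among the edges of reduced cost at most $t$ can be found in $O(\sqrt m)$ passes~\cite{EIK01}. Sample $\lceil m^{3/2}\ln m\rceil$ edges. By binary search among their reduced costs and $\pm\infty$, find consecutive values $t_-<t_+$ such that deficiency $d$ is attainable at $t_+$ but not at $t_-$. The matching at $t_+$ is our first candidate. For the second, start from a maximum matching at $t_-$ and augment at most $z=\lceil\sqrt m\rceil$ times, stopping at deficiency $d$. Each augmentation uses a path that minimizes the largest reduced cost. Return the better candidate of deficiency at most $d$.

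For the analysis, sort all edges by reduced cost and take the shortest prefix containing a matching of deficiency $d$. If at most $z$ of its edges lie above $t_-$, the second candidate is optimal. This covers prefixes of length at most $z$. For a longer prefix, one of its last $z$ edges is sampled with probability at least $1-1/m$. Then either that edge has reduced cost at most $t_-$ and the previous case applies, or $t_+$ is the optimum.
\end{proof}

\section{Minimum-cost perfect matching by skipping scales}\label{sec:exact}

In this section we prove the following reduction. It accesses the costs only through BCP structures, the two subroutines, and evaluations of single edges.

\begin{theorem}\label{thm:reduction}
Let $1\le g\le3/2$, and suppose that $R(m)\le m^{g+o(1)}\Phi$ for an instance and all its sub-instances. Then a state of gap zero can be computed in $m^{3/2+g/4+o(1)}\Phi$ expected time.
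\end{theorem}

\subsection{Overview of the algorithm}

The algorithm is recursive. Instances smaller than a sufficiently large constant are solved by the Hungarian algorithm. A call on an instance of size $m$ uses the parameters
\[
K=\lceil m^{g/2}\rceil,\qquad h=\lceil m^{1/2-g/4}\rceil,\qquad \ell=\lceil2h\ln m\rceil,\qquad \sigma=\lceil\sqrt{\log_2m}\,\rceil .
\]
It works on a shrinking sub-instance $J$ whose size lies in $(m/2,m]$, using three procedures.

Given a state $(M,\pi)$ of $J$ with gap $\theta>0$, call an edge \emph{live} if its reduced cost is at most $2m\theta$. We refer to the edges of $M$ as \emph{pairs}; all of them are live. A set of pairs spans a sub-instance. It is \emph{small} if it has at most $m/2$ pairs, and \emph{large} otherwise.

\begin{lemma}[\Split]\label{lem:split}
In one pass, the pairs can be partitioned into a \emph{deferred} set $S$ and nonempty \emph{pieces} $P_1,P_2,\dots$ with the following properties.
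\begin{enumerate}[(i)]\itemsep0pt
\item No live edge $(a,b)$ has $a$ in $P_i$ and $b$ in $P_j$ with $i>j$.
\item $|S|$ is at most $1/h$ times the total size of the small pieces.
\item If there is a large piece, then its live edges form a connected graph of diameter at most $8\ell+1$ on its nodes. Each of these edges belongs to a perfect matching of $J$ of cost at most $\opt(J)+3m^2\theta$.
\end{enumerate}
\end{lemma}

\begin{lemma}[\Merge]\label{lem:merge}
Given a state of gap zero for every piece, a state of gap zero for $J$ can be computed in $O(|S|+1)$ passes.
\end{lemma}

\begin{lemma}[\Repair]\label{lem:repair}
Given any potential $\hat\pi$ on $J$, a state of $J$ can be computed in $m^{o(1)}(R(m)+K^2\Phi)$ expected time with the following guarantee. Suppose that some optimal potential $\pi^*$ and some $\tau\ge0$ satisfy $|\hat\pi(v)-\pi^*(v)|\le\tau$ for all but at most $K$ nodes $v$. Then, with probability at least $1/2$, the gap is at most $m^{2\sigma+2}\tau$. The procedure is not given $\tau$ or the exceptional nodes.
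\end{lemma}

Initially $J$ is the whole instance, with an arbitrary state. We repeat the following steps, and call one execution of Steps 2--4 a \emph{round}.
\begin{enumerate}
\item If the gap is zero, leave the loop. Otherwise apply \Split\ and solve the small pieces recursively. If there is no large piece, leave the loop. Otherwise replace $J$ by the large piece, restrict the state to it, and let $L$ be the graph of its live edges as defined in this \Split.
\item Let $\Lambda=\lceil4\log_2m\rceil$. Give each node of $L$ an independent weight in $\{1,\dots,\Lambda\}$, taking the value $j$ with probability proportional to $2^j$. The weight of a path is the sum of the weights of its nodes. Choose a uniformly random root $s$ and compute a tree of minimum-weight paths from $s$ in $L$. Let $\hat\pi$ be the potential with $\hat\pi(s)=0$ that makes every tree edge tight.
\item Apply \Repair\ to $\hat\pi$. Adopt the resulting state if its gap is smaller than the current one.
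\item Apply \Halve\ $\lceil(2\sigma+7)\log_2m\rceil$ times.
\end{enumerate}
After leaving the loop, we undo the splits in reverse order using \Merge. The output always has gap zero.

Step 2 takes one pass. Indeed, with weights on nodes, Dijkstra's algorithm fixes the distance of a node when it first discovers it, so the node can be deleted from the BCP structure at that moment.

\subsection{Bounding the number of rounds}

We first show that deleting edges that are likely to lie on a minimum-weight path increases the expected distance. Let $\dist_L$ denote distance under the random weights, and put $H=\Lambda(8\ell+2)+1$. By Lemma~\ref{lem:split}(iii), all distances in $L$ are less than $H$. For a set $F$ of edges of $L$, let $p_F(s,v)$ be the probability that some minimum-weight path from $s$ to $v$ in $L$ uses an edge of $F$.

\begin{lemma}\label{lem:delete}
For all nodes $s,v$ and every fixed $F$,
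\[
\E\bigl[\min\{H,\dist_{L\setminus F}(s,v)\}\bigr]-\E\bigl[\dist_L(s,v)\bigr]\ \ge\ \tfrac14\bigl(p_F(s,v)-m^{-2}\bigr).
\]
\end{lemma}

\begin{proof}
Write $F=\{e_1,e_2,\dots\}$, let $L_i=L\setminus\{e_1,\dots,e_i\}$, and let $X_i=\min\{H,\dist_{L_i}(s,v)\}$. Let $E_i$ be the event that all weights exceed $1$, that $X_{i-1}<H$, and that $e_i$ lies on a minimum-weight $s$--$v$ path of $L_{i-1}$. If a minimum-weight path of $L$ meets $F$, then it survives until the first of its edges is deleted. Some weight equals $1$ with probability at most $2m/(2^\Lambda-1)\le m^{-2}$. Hence $\sum_i\Pr[E_i]\ge p_F(s,v)-m^{-2}$.

Take a weight assignment in $E_i$, with $X_{i-1}=x$, and lower the weights of both endpoints of $e_i$ by $1$. This map is injective and multiplies probabilities by $1/4$. Under the new weights, the distance in $L_{i-1}$ is at most $x-2$.

Now consider an $s$--$v$ path in $L_i$. If it contains at most one endpoint of $e_i$, its new weight is at least $x-1$. If it contains both, shortcutting it through $e_i$ removes a node. So its old weight was at least $x+1$, and its new weight is again at least $x-1$. Thus $X_i\ge X_{i-1}+1$ under the new weights. As $X_i\ge X_{i-1}$ always, we get $\E[X_i-X_{i-1}]\ge\Pr[E_i]/4$. Summing over $i$ proves the lemma.
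\end{proof}

\begin{lemma}\label{lem:rounds}
The expected number of rounds in a call is $O(mH/K)$.
\end{lemma}

\begin{proof}
Let $V$ be the node set of $L$, so that $m<|V|\le2m$. We measure progress by
\[
\Psi(L)=\sum_{s,v\in V}\bigl(H-\E[\dist_L(s,v)]\bigr)\in[0,4m^2H].
\]
Consider one round, and condition on everything before it. Let $\theta$ be the gap used by the \Split\ that produced $L$, and let $(M,\pi)$ be the restricted state, whose gap is at most $\theta$. Let $\theta'$ be the gap at the end of the round. Suppose that another round follows, with graph $L'$.

By Lemma~\ref{lem:split}(iii), each edge $e$ of $L'$ lies in a perfect matching $M_e$ of $J$ with
\begin{equation}\label{eq:near}
c(M_e)\le\opt(J)+3m^2\theta'.
\end{equation}
Step 4 ensures $3m^2\theta'\le\theta$. Hence $c_\pi(e)\le c_\pi(M_e)\le c_\pi(M)+\theta\le2\theta$. So $L'$ is a subgraph of $L$, and $\Psi$ never increases.

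Fix an optimal potential $\pi^*$ of $J$. For a set $F$ of edges of $L$, let $w(F)=|V|^{-1}\sum_{s,v}p_F(s,v)$. This bounds the expected number of nodes whose tree path meets $F$. Let $t^*$ be the least $t\ge0$ such that
\[
w\bigl(\{e\in L: c_{\pi^*}(e)>t\}\bigr)\le K/2 .
\]
Note that $t^*$ does not depend on the random choices of this round.

By Markov's inequality, with probability at least $1/2$, all but at most $K$ nodes have a tree path whose edges all satisfy $c_{\pi^*}(e)\le t^*$. Shift $\pi^*$ so that $\pi^*(s)=0$. Across a tree edge $e$, the difference $\hat\pi-\pi^*$ changes by $\pm c_{\pi^*}(e)$. So $|\hat\pi-\pi^*|\le2mt^*$ at those nodes. By Lemma~\ref{lem:repair} and Step 4, with probability at least $1/4$ we obtain
\[
\theta'\le m^{-(2\sigma+7)}\cdot m^{2\sigma+2}\cdot2mt^*=2m^{-4}t^* .
\]
Call the round \emph{successful} in this case.

If $t^*=0$, a successful round is the last one. Otherwise let $F=\{e\in L:c_{\pi^*}(e)\ge t^*\}$. The minimality of $t^*$ gives $w(F)>K/2$. After a successful round, \eqref{eq:near} shows that every edge $e$ of $L'$ satisfies
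\[
c_{\pi^*}(e)\le c(M_e)-\opt(J)\le3m^2\theta'<t^* .
\]
Thus $L'$ is a subgraph of $L\setminus F$, and Lemma~\ref{lem:delete} yields
\[
\Psi(L)-\Psi(L')\ \ge\ \tfrac14\bigl(|V|\,w(F)-4\bigr)\ \ge\ mK/16 .
\]
There are therefore at most $64mH/K+1$ successful rounds. Each round is successful with probability at least $1/4$, whatever happened before it.
\end{proof}

\subsection{Splitting and merging}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Form a directed graph on the pairs, with an arc from $(a,b)$ to $(a',b')$ whenever $(a,b')$ is live. Compute its strongly connected components in topological order, using two depth-first searches. Each small component becomes a piece.

A large component, if there is one, is cut further as follows, ignoring arc directions. While more than $m/2$ of its pairs remain, grow a breadth-first ball around any remaining pair. Stop as soon as the ball is large, or else the next layer has size at most $1/h$ times that of the ball. Since $(1+1/h)^\ell\ge m$, this happens at radius at most $\ell$.

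If the ball is small, make it a piece, defer the next layer, and continue with the remaining pairs. If the ball is large, complete the search. Let $O_r$ be the set of remaining pairs at distance more than $r$ from the center, including unreachable ones. There is an $r\in[\ell,2\ell]$ with $|O_r\setminus O_{r+1}|\le|O_{r+1}|/h$, for otherwise $|O_{2\ell}|\ge1$ and $|O_\ell|>(1+1/h)^\ell\ge m$. Make the ball of radius $r$ the large piece, make $O_{r+1}$ a small piece if it is nonempty, defer the layer between them, and stop. If instead the process ends because at most $m/2$ pairs remain, these pairs form a small piece.

Every pair is discovered once, so this takes one pass. Pieces cut from the same component have no arcs between them. Placing them at that component's position in the order therefore gives (i). Every deferred layer is charged to its own small piece, which gives (ii).

Any two pairs of the large piece are joined within it by at most $4\ell$ arcs, which gives the diameter bound in (iii). Finally, a live edge of the large piece is either a pair or an arc on a simple directed cycle. Exchanging along that cycle gives a perfect matching of reduced cost at most $\theta+m\cdot2m\theta\le3m^2\theta$. Since $D(\pi)\le\opt(J)$, this proves (iii).
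\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Let $(M,\pi)$ be the state that was split, and let $(M_j,\pi_j)$ be the given state of $P_j$. We first replace $\pi_j$ by an optimal potential close to $\pi$. The residual graph of $M_j$ has an arc $a\to b$ of length $c(a,b)$ for every edge of the piece, and an arc $b\to a$ of length $-c(a,b)$ for every edge of $M_j$. With $\dist$ denoting distance in this graph, put
\[
\pi'(v)=\min_w\bigl(\dist(v,w)+\pi(w)\bigr).
\]
One run of Dijkstra's algorithm, on costs reduced by $\pi_j$, computes $\pi'$. By the triangle inequality, $\pi'$ is feasible on $P_j$ and makes $M_j$ tight. Taking $w=v$ shows $\pi'\le\pi$. Under $c_\pi$, a simple residual path has length at least $-c_\pi(M_j)$. As $M_j$ is optimal, $c_\pi(M_j)$ is at most the reduced cost of the pairs of $P_j$, and hence at most $\theta$. So $\pi'\ge\pi-\theta$.

Now use the potential $\pi'+j\theta$ on $P_j$. An edge $(a,b)$ with $a$ in $P_i$ and $b$ in $P_j$ has new reduced cost at least $c_\pi(a,b)+(j-i-1)\theta$. This is nonnegative for $i<j$. It is also nonnegative for $i>j$, because then $c_\pi(a,b)>2m\theta$. We thus have a feasible potential on all the pieces that makes $\bigcup_jM_j$ tight. Extend it to the deferred nodes and perform $|S|$ Hungarian searches.
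\end{proof}

\subsection{Repairing a guess}

We now prove Lemma~\ref{lem:repair}. Let $W$ be the set of at most $K$ exceptional nodes, and let $M^*$ be an optimal matching of $J$. The procedure does not use $W$, $\pi^*$, $M^*$, or $\tau$.

\paragraph{Restoring feasibility.}
Repeat $K$ times: set aside both endpoints of an edge that minimizes $c_{\hat\pi}$ among the remaining nodes. Let $\eta\ge0$ be least such that all remaining edges have $c_{\hat\pi}\ge-\eta$. If $\eta>0$, there are $K+1$ disjoint edges with $c_{\hat\pi}\le-\eta$. One of them avoids $W$, so $\eta\le2\tau$.

Lower $\hat\pi$ by $\eta$ on the remaining nodes of $A$, and extend the result feasibly to the nodes set aside. The new potential is within $3\tau$ of $\pi^*$ outside a set of at most $3K$ nodes. Consequently, all but at most $3K$ edges of $M^*$ have reduced cost at most $6\tau$.

\paragraph{Searching with anchors.}
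We could now finish with one call to \Bottleneck\ and $3K$ Hungarian searches, but each search might visit the entire instance. To keep the searches short, we let them end at random nodes.

A \emph{stage} receives a feasible potential $\pi_0$, a probability $\lambda$, and a matching $N$ of deficiency at most $d$ whose edges have reduced cost at most $\beta$. It makes each node of $B$ an \emph{anchor} independently with probability $\lambda$, and builds the following network.
\begin{itemize}\itemsep0pt
\item Each node of $A$ supplies one unit, and each node of $B$ demands one unit.
\item Each edge $(a,b)$ is an uncapacitated arc $a\to b$ of cost $c(a,b)$. The costs of the edges of $N$ are lowered to make them tight.
\item An extra node $o$, of potential $0$, is exempt from flow conservation. Each anchor $b$ has unit-capacity arcs $b\to o$ of cost $\pi_0(b)$ and $o\to b$ of cost $-\pi_0(b)$.
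\end{itemize}
With the flow $N$ and the potential $\pi_0$, all residual arcs have nonnegative reduced cost. We preserve this property by successive shortest paths, in two loops.

First, from each node of $A$ with unsent supply, run Dijkstra's algorithm until it settles $o$ or a node with unmet demand. If this happens at distance $\delta_0$, raise the potential of every settled node by $\delta_0$ minus its distance, and push one unit along the path.

Second, from each node whose demand is still unmet, run Dijkstra's algorithm backward until it settles $o$. Lower the potentials in the same way, and push one unit from $o$. Such a path exists: $o$ has positive net inflow, so it has a residual path to a node of $A$, which has an arc to every node of $B$.

There are at most $2d$ searches, and the potential of $o$ never changes. At the end each $a\in A$ sends its unit to a node $x(a)\in B$. Call $|x^{-1}(b)|$ the \emph{load} of $b$. The final potential $\pi$ is feasible for the true costs, and complementary slackness gives the following.
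\begin{enumerate}[(a)]\itemsep0pt
\item $c_\pi(a,x(a))\le\beta$ for every $a\in A$.
\item Every load is $1$, except that an anchor $b$ may have load $2$, in which case $\pi(b)\ge\pi_0(b)$, or load $0$, in which case $\pi(b)\le\pi_0(b)$.
\end{enumerate}
Let $Y$ be the set of nodes of $B$ settled by at least one search. Then $\pi=\pi_0$ on $B\setminus Y$.

\begin{lemma}\label{lem:local}
The searches can be implemented so that $\E|Y|\le2d/\lambda$ and a stage takes $O((m+d|Y|)\Phi)$ time.
\end{lemma}

\begin{proof}
Toss the coin for $b$ when $b$ is first settled. If it is an anchor, its two arcs with $o$ are still unused and have reduced cost zero, so we can end the search at once. Each search therefore reveals at most one new anchor. The expected number of tosses needed to reveal $2d$ anchors is $2d/\lambda$.

In a forward search, every settled node of $A$ other than the source sends its unit to a settled node of $B$. In a backward search, we settle $x(a)$ no later than immediately after $a$, which is allowed because the residual arc $x(a)\to a$ has reduced cost zero. Loads never exceed $2$, so each search settles $O(|Y|)$ nodes.

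Arcs from $A$ to $B$ are handled by a BCP structure between the settled nodes of one side and the unsettled nodes of the other. The remaining arcs, including the lowered ones, number $O(1)$ per node of $A\cup B$ and are kept in a heap. We build the BCP structure once for each loop. After a search we undo its updates, reinserting nodes with their new potentials, as in the rewinding mechanism of~\cite{ACX19}.
\end{proof}

The map $x$ is not a matching. The next lemma shows, however, that only the anchors with wrong potentials contribute to the deficiency.

\begin{lemma}\label{lem:anchors}
Suppose that $|\pi_0(b)-\pi^*(b)|\le3\tau$ for all $b\in B\setminus W'$, and that $W'$ contains $z$ anchors. Then there is a matching of deficiency at most $z$ whose edges satisfy $c_\pi\le6\tau+m\beta$.
\end{lemma}

\begin{proof}
Let $\delta=\pi-\pi^*$, so that $c_\pi(a,b)=c_{\pi^*}(a,b)-\delta(a)+\delta(b)$. Let $M^*(a)$ be the partner of $a$ in $M^*$. By (a) and the feasibility of $\pi^*$, we have $\delta(x(a))-\delta(a)\le\beta$. Since $M^*$ is tight under $\pi^*$,
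\begin{equation}\label{eq:step}
0\ \le\ c_\pi(a,M^*(a))\ =\ \delta(M^*(a))-\delta(a)\ \le\ \beta+\delta(M^*(a))-\delta(x(a)).
\end{equation}

For each $a\in A$, draw an arc from $x(a)$ to $M^*(a)$. Each node of $B$ has in-degree $1$ and out-degree equal to its load. So the arcs decompose into cycles and trails, where each trail leads from an anchor of load $2$ to an anchor of load $0$, and no two trails share an endpoint. At most $z$ trails have an endpoint in $W'$.

Any other trail starts at a node with $\delta\ge-3\tau$ and ends at a node with $\delta\le3\tau$, by (b). Summing \eqref{eq:step} along it shows that each of its edges $(a,M^*(a))$ has reduced cost at most $6\tau+m\beta$. Reassign each such $a$ to $M^*(a)$. This brings both endpoints of the trail to load $1$ and changes no other load. At most $z$ nodes of load $2$ remain, and dropping one edge at each gives the matching.
\end{proof}

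\paragraph{Reducing the deficiency to zero.}
Put $\rho=16\sigma$ and $\gamma=\rho2^\sigma$. Starting from $d_0=K_0=3K$ and $\beta_0=6\tau$, define
\[
d_{i+1}=\lfloor d_i/2^\sigma\rfloor,\qquad K_{i+1}=3\rho\gamma K_i,\qquad \beta_{i+1}=6\tau+m\kappa\beta_i .
\]
Since $d_0<m\le2^{\sigma^2}$, we have $d_\sigma=0$.

For $i=0,1,\dots$, call \Bottleneck\ on the current potential with deficiency $d_i$. If $d_i=0$, return the resulting state. Otherwise run a stage on the resulting matching with $\lambda=d_i/(\gamma K_i)$, and continue with the potential it produces. If $|Y|$ ever exceeds $2\rho\gamma K_i$, abort and return an arbitrary state.

Because $d_iK_i\le9K^2(3\rho^2)^\sigma$ and $\gamma=m^{o(1)}$, each stage takes $O(m\Phi)+K^2m^{o(1)}\Phi$ time. This proves the time bound in Lemma~\ref{lem:repair}.

For the guarantee, we maintain two invariants at the start of iteration $i$:
\begin{itemize}\itemsep0pt
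\item the current potential is within $3\tau$ of $\pi^*$ on $B\setminus W_i$, for a set $W_i$ of size at most $K_i$;
\item some matching of deficiency at most $d_i$ has all reduced costs at most $\beta_i$.
\end{itemize}
Both hold for $i=0$. Assume that they hold for $i$. \Bottleneck\ returns a matching with $\beta\le\kappa\beta_i$, except with probability $2/m$. By Lemma~\ref{lem:local} and Markov's inequality, the stage aborts with probability at most $1/\rho$. The expected number of anchors in $W_i$ is at most $d_i/\gamma$, so there are more than $d_{i+1}$ with probability at most $1/\rho$. If none of these failures occurs, then $W_{i+1}=W_i\cup Y$ and Lemma~\ref{lem:anchors} give the invariants for $i+1$.

The total failure probability is at most $2\sigma/\rho+2(\sigma+1)/m<1/2$. For large $m$ we have $\beta_{i+1}\le m^2\beta_i$, so the final gap is at most $m\kappa\beta_\sigma\le m^{2\sigma+2}\tau$. This proves Lemma~\ref{lem:repair}.

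\paragraph{Putting it together.}
A round, together with one \Split\ and the fixed cost of one \Merge, takes $m^{o(1)}(R(m)+K^2\Phi)=m^{g+o(1)}\Phi$ expected time. By Lemma~\ref{lem:rounds}, the expected number of rounds is $m^{1+o(1)}h/K$. The small pieces of a call are disjoint, so at most $m/h$ pairs are deferred, and each costs one pass in \Merge. Excluding recursion, a call thus takes expected time
\[
m^{o(1)}\bigl(m^{1+g/2}h+m^2/h\bigr)\Phi=m^{3/2+g/4+o(1)}\Phi .
\]
The recursive calls are on disjoint instances of size at most $m/2$, so the same bound holds in total. This proves Theorem~\ref{thm:reduction}. Together with Lemmas~\ref{lem:kernel} and~\ref{lem:generic}, the case $g=3/2$ proves Theorem~\ref{thm:exact}(ii).

\section{Almost-linear-time cost scaling in the plane}\label{sec:plane}

In this section we show that $R(m)=m^{1+o(1)}$ for standard costs. We first reduce both subroutines to flow computations on a compact approximation of the reduced costs (Section~\ref{sec:flows}), and then construct the approximation (Section~\ref{sec:construct}). Combining compact representations of geometric graphs with fast flow algorithms is a known technique; see for instance~\cite{CCCK24}. The difficulty here is that a reduced cost is a difference of nearly equal quantities, so approximating the distances themselves does not suffice.

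\subsection{From product partitions to flows}\label{sec:flows}

Let $f\ge0$ be a function on $P\times Q$. A \emph{product partition} of $f$ is a partition of $P\times Q$ into \emph{blocks} $P_i\times Q_i$, with nonnegative weights $\mu_i$ on $P_i$ and $\nu_i$ on $Q_i$, such that
\[
\mu_i(a)\nu_i(b)\ \le\ f(a,b)\ \le\ \kappa\,\mu_i(a)\nu_i(b)\qquad\text{for all }(a,b)\in P_i\times Q_i,
\]
where $\kappa$ is a constant integer. We write $\tilde f(a,b)=\mu_i(a)\nu_i(b)$. The \emph{size} of the partition is $\sum_i(|P_i|+|Q_i|)$.

We use two published results. In a network with $z$ arcs whose demands, capacities, and costs are integers bounded by $\poly(z)$, an integral minimum-cost flow, and in particular a maximum flow, can be found in $z^{1+o(1)}$ time~\cite{CKLPPS22,BCKLPPSS23}. Shortest paths with such integer lengths and no negative cycle can be found in $z\polylog z$ expected time~\cite{BNW22}. Applied to the residual network, the latter gives optimal node potentials.

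\begin{lemma}\label{lem:flows}
Suppose that, for every feasible $\pi$, a product partition of $c_\pi$ of size at most $z$ can be computed in $z^{1+o(1)}$ expected time, where $m\le z\le\poly(m)$. Then \Halve\ and \Bottleneck\ take $z^{1+o(1)}$ expected time, and \Bottleneck\ never fails.
\end{lemma}

\begin{proof}
Sort each $Q_i$ by $\nu_i$. Create a chain of $|Q_i|$ auxiliary nodes, in which the $j$th has arcs of cost zero to the $(j-1)$st and to the $j$th node of $Q_i$. For $a\in P_i$, the nodes $b\in Q_i$ with $\tilde c_\pi(a,b)$ below a threshold form a prefix. One arc from $a$ into the chain connects $a$ to exactly this prefix. All these arcs have capacity $m+1$. An integral flow through the chains is converted into a matching by one scan of each chain.

For \Bottleneck, we find the least value $t$ of $\tilde c_\pi$ such that the edges with $\tilde c_\pi\le t$ contain a matching of deficiency $d$. A value is tested by one maximum flow. The sorted lists let us count the edges whose value lies in an open interval and sample one uniformly, in $O(z\log z)$ time. Randomized binary search therefore finds $t$ with $O(\log m)$ tests in expectation. The resulting matching is within a factor $\kappa$ of the best.

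For \Halve, let $(M,\pi)$ have gap $\theta>0$. Put $\eta=\theta/(4\kappa m)$, and let $j^*$ be least with $2^{j^*}>4\kappa m$. For each block, each $a\in P_i$, and each $0\le j\le j^*$, connect $a$ to the prefix with $\tilde c_\pi<2^j\eta$ by an arc of cost $\lfloor2^{j-1}\rfloor$. Add one more auxiliary node that connects all of $A$ to all of $B$ at cost $2^{j^*}$. Distances in this acyclic network satisfy
\[
\eta\dist(a,b)\le c_\pi(a,b),\qquad\text{and}\qquad c_\pi(a,b)\le\kappa\eta\,(2\dist(a,b)+1)\quad\text{if }\dist(a,b)<2^{j^*}.
\]
Compute a minimum-cost flow sending one unit from each node of $A$ and one unit to each node of $B$. Let $Z$ be its cost, $M'$ the corresponding perfect matching, and $y$ an optimal node potential. Since $\eta Z\le c_\pi(M)\le\theta$, we have $Z<2^{j^*}$. Therefore
\[
c_\pi(M')\le\kappa\eta(2Z+m)=2\kappa\eta Z+\theta/4 .
\]
If $\eta Z\le\theta/(8\kappa)$, return $(M',\pi)$, whose gap is at most $\theta/2$.

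Otherwise, note that no arc is saturated. Hence $y(a)-y(b)\le\dist(a,b)$ for every edge, and $D(y)=Z$. So $\pi+\eta y$ is feasible, and its dual value exceeds that of $\pi$ by more than $\theta/(8\kappa)$. Replace $\pi$ by it and repeat, with the same $M$ and $\theta$ and a new product partition. The dual value can rise by at most $\theta$ in total, so there are at most $8\kappa$ repetitions.
\end{proof}

\subsection{Constructing a product partition}\label{sec:construct}

Call a nonnegative function of $(a,b)$ \emph{simple} if a product partition of its restriction to any subsets of total size $N$ can be computed in $O(N\polylog N)$ time. Below, functions of one argument are assumed to be computable in constant time, and only a constant number of rules is ever applied.

\begin{lemma}\label{lem:simple}
The following are simple:
\begin{enumerate}[(i)]\itemsep0pt
\item nonnegative functions of $a$ alone or of $b$ alone;
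\item sums and products of simple functions, and quotients with positive denominator;
\item functions defined by cases, each case being simple, according to a condition on one argument or a comparison $x(a)\le y(b)$;
\item $|x(a)-y(b)|$ for real-valued $x,y$, and $\norm{x(a)-y(b)}_2$ for $\mathbb R^2$-valued $x,y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) and conditions on one argument are immediate. For a comparison, sort all values $x(a)$ and $y(b)$ together, putting the $x$-values first in ties, and cut the list in the middle. The pairs separated by the cut form two blocks, and on each block the comparison has a fixed outcome. Recursing on both halves puts each node in $O(\log N)$ blocks. This proves (iii).

For (ii), partition the second function within each block of the first. We obtain blocks carrying two approximations $\mu(a)\nu(b)$ and $\mu'(a)\nu'(b)$, which can be multiplied or divided directly. For a sum, first separate the nodes according to which of their weights vanish. Where all weights are positive, comparing $\mu(a)/\mu'(a)$ with $\nu'(b)/\nu(b)$ decides which product is larger. The larger product approximates the sum.

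For (iv), each block of the comparison has a value $t$ lying between its $x$-values and its $y$-values. On that block, $|x(a)-y(b)|=|x(a)-t|+|y(b)-t|$. Finally, the Euclidean norm is within a constant factor of the $L_1$ norm.
\end{proof}

Let $\pi$ be feasible. On edges with a dummy endpoint, $c_\pi(a,b)=|\pi(a)-\pi(b)|$ is simple. For $L_1$ costs, after comparing the two coordinates, $c_\pi$ has the form $|x(a)-y(b)|$ and is again simple.

It remains to treat real points with $p=2$ and $q\in\{1,2\}$. Write $\norm{\cdot}$ for the Euclidean norm. Call the points of $A$ \emph{sites}, and put $f_a(x)=\norm{x-a}^q-\pi(a)$. A \emph{cell} is a region $\Delta$ of the plane together with a site $a_0$, its \emph{owner}. A site $a$ \emph{conflicts} with the cell if $g_a=f_a-f_{a_0}$ is negative somewhere on $\Delta$.

\begin{lemma}\label{lem:cells}
Given a set of $r$ sites, one can cover $B$ in $r^{O(1)}+O(|B|)$ time by $O(r)$ semialgebraic cells of constant complexity that conflict with none of these $r$ sites. For each cell $\Delta$, the function $c_\pi$ is simple on the pairs $(a,b)$ in which $b\in\Delta$ and $a\in A$ does not conflict with $\Delta$.
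\end{lemma}

\begin{proof}
We have $c_\pi(a,b)=g_a(b)+c_\pi(a_0,b)$, and the last term is a nonnegative function of $b$. So it suffices to show that $g_a(b)$ is simple. We use the fact that power diagrams and additively weighted Voronoi diagrams of $r$ sites have complexity $O(r)$ and can be built in polynomial time~\cite{AKL13}.

\emph{The case $q=2$.} Triangulate the power diagram of the $r$ sites within a box containing $B$. Each $g_a$ is affine. If $b$ has barycentric coordinates $\lambda_1(b),\lambda_2(b),\lambda_3(b)$ in a triangle with vertices $v_1,v_2,v_3$, then $g_a(b)=\sum_ig_a(v_i)\lambda_i(b)$. All factors are nonnegative when $a$ does not conflict, so this function is simple.

\emph{The case $q=1$.} From the $r$ sites, discard one at a time any site whose function is nowhere below that of another remaining site. Fix a remaining site $a_0$ and move it to the origin. For any site $a$, write $w=\pi(a)-\pi(a_0)$ and $\xi=\norm a^2-w^2$. For $x=\rho u$, with $\rho\ge0$ and $u$ a unit vector, we have $g_a(x)=\norm{x-a}-\rho-w$, and so
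\begin{equation}\label{eq:conic}
g_a(x)\cdot\bigl(\norm{x-a}+\rho+w\bigr)=\xi-2\rho\,(\langle u,a\rangle+w).
\end{equation}
The second factor on the left is at least $\norm a+w$.

Every other remaining site has $|w|<\norm a$. For such a site, $g_a(x)\ge0$ is thus equivalent to $\rho\cdot2(\langle u,a\rangle+w)/\xi\le1$. Hence the Voronoi region of $a_0$ is described by the upper envelope of $0$ and these affine functions of $u$. Cutting the region at the breakpoints of the envelope gives cells
\[
\Delta=\{\rho u:\ u\in\Gamma,\ \rho\ge0,\ \rho\,\psi(u)\le1\},
\]
where $\Gamma$ is an arc of the unit circle and $\psi$ is an affine function that is nonnegative on $\Gamma$. Each breakpoint corresponds to a finite or infinite end of a Voronoi edge, so there are $O(r)$ cells in all.

Now let $a$ be any site that does not conflict with $\Delta$. Since $g_a(0)\ge0$, we have $w\le\norm a$. If $w<-\norm a$, then $g_a$ is the sum of $-\norm a-w>0$ and the corresponding function for $w=-\norm a$, which is nonnegative everywhere. We may therefore assume $|w|\le\norm a$. Then $\xi\ge0$, and both sides of \eqref{eq:conic} are nonnegative on $\Delta$. The right side equals
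\begin{equation}\label{eq:numerator}
\xi\,(1-\rho\psi(u))+\rho\,\chi_a(u),\qquad\text{where }\chi_a(u)=\xi\psi(u)-2(\langle u,a\rangle+w).
\end{equation}
Taking $\rho=1/\psi(u)$, or $\rho\to\infty$ when $\psi(u)=0$, shows that $\chi_a\ge0$ on $\Gamma$.

We claim that $|\chi_a(u)|$ is simple, where $u$ is the direction of $b$. If $\chi_a$ is constant, this is clear. Otherwise, up to a positive factor depending on $a$, it has the form $\alpha-\langle u,v\rangle$, where $\alpha$ and the unit vector $v$ depend only on $a$. For unit vectors $u$,
\[
|\alpha-\langle u,v\rangle|=
\begin{cases}
(\alpha-1)+\frac12\norm{u-v}^2&\text{if }\alpha\ge1,\\
(-\alpha-1)+\frac12\norm{u+v}^2&\text{if }\alpha\le-1,\\
\frac12\norm{u-v_1}\cdot\norm{u-v_2}&\text{if }|\alpha|<1,
\end{cases}
\]
where $v_1$ and $v_2$ are the two zeros of $\chi_a$ on the unit circle. The last case is the formula for the altitude of a triangle inscribed in the unit circle. Lemma~\ref{lem:simple} proves the claim, and so \eqref{eq:numerator} is simple.

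Finally, compare $\rho=\norm b$ with $-w$. If $\rho+w\le0$, then $g_a(b)=\norm{b-a}+|\rho+w|$. Otherwise $g_a(b)$ is \eqref{eq:numerator} divided by the positive quantity $\norm{b-a}+|\rho+w|$. Both expressions are simple.
\end{proof}

The pairs with conflicts are handled by random sampling, following Clarkson~\cite{Cla87}.

\begin{lemma}\label{lem:partition}
For standard costs and any feasible $\pi$, a product partition of $c_\pi$ of size $m^{1+o(1)}$ can be computed in $m^{1+o(1)}$ expected time.
\end{lemma}

\begin{proof}
Only the two cases of Lemma~\ref{lem:cells} remain. Let $r=2^{\lceil\sqrt{\log_2m}\rceil}$, increased to a sufficiently large constant if necessary. Consider a subproblem with $N$ sites and a set $B'\subseteq B$. If $N\le r$, output the blocks $\{a\}\times B'$, on which $c_\pi$ depends on $b$ alone.

Otherwise, sample $r$ sites and build the cells of Lemma~\ref{lem:cells} for $B'$. Viewed in the space of parameters $(a,\pi(a))\in\mathbb R^3$, the sites conflicting with a cell form a semialgebraic range of constant complexity. These ranges have bounded VC-dimension. By the $\eps$-net theorem~\cite{HW87}, with probability at least $1/2$ every such range that avoids the sample contains $O(N\log r/r)$ sites. Compute the conflicts by brute force, and resample until this bound holds for all cells.

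Assign each point of $B'$ to one cell containing it. For each cell, partition the pairs formed by its points and its nonconflicting sites using Lemma~\ref{lem:cells}. Then recurse on its points and its conflicting sites.

A subproblem takes $r^{O(1)}(N+|B'|)\polylog m$ expected time, and the size of its output obeys the same bound. The recursion has depth $O(\sqrt{\log m})$. On each level the sets $B'$ are disjoint, and the total number of sites grows by a factor $O(\log r)$. The total time and size are therefore
\[
m\cdot r^{O(1)}(\log r)^{O(\sqrt{\log m})}\polylog m=m^{1+o(1)} .\qedhere
\]
\end{proof}

\paragraph{Putting it together.}
Lemmas~\ref{lem:flows} and~\ref{lem:partition} give $R(m)=m^{1+o(1)}$ for standard costs, on every sub-instance. The reduction of Section~\ref{sec:prelim} produces an instance of size $m=O(k\log2k)$, on which BCP operations take $\polylog m$ time. Theorem~\ref{thm:reduction} with $g=1$ now proves Theorem~\ref{thm:exact}(i).

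For Theorem~\ref{thm:approx}, call \Bottleneck\ on this instance with $\pi=0$ and $d=0$. The resulting state has gap at most $m\kappa\opt$. After $\lceil\log_2(m\kappa/\eps)\rceil$ calls to \Halve, the gap is at most $\eps\opt$. The matching then has cost at most $D(\pi)+\eps\opt\le(1+\eps)\opt$.

For Corollary~\ref{cor:matrix}, keeping one heap per row gives a BCP structure with $\Phi=O(n\log n)$. Taking each edge as its own block gives a product partition of size $O(m^2)$, so both subroutines take $m^{2+o(1)}\le m^{1+o(1)}\Phi$ time by Lemma~\ref{lem:flows}. Theorem~\ref{thm:reduction} with $g=1$ gives the bound $n^{11/4+o(1)}$.

\begin{thebibliography}{99}\small\itemsep0pt

\bibitem{ACRX22} P.~K. Agarwal, H.-C. Chang, S. Raghvendra, and A. Xiao. Deterministic, near-linear $\eps$-approximation algorithm for geometric bipartite matching. \emph{STOC}, 2022.

\bibitem{ACX19} P.~K. Agarwal, H.-C. Chang, and A. Xiao. Efficient algorithms for geometric partial matching. \emph{SoCG}, 2019. arXiv:1903.09358.

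\bibitem{AES99} P.~K. Agarwal, A. Efrat, and M. Sharir. Vertical decomposition of shallow levels in 3-dimensional arrangements and its applications. \emph{SIAM J. Comput.} 29, 1999.

\bibitem{AKM16} A. Asinowski, B. Keszegh, and T. Miltzow. Counting houses of Pareto optimal matchings in the house allocation problem. \emph{Discrete Math.} 339, 2016.

\bibitem{AKL13} F. Aurenhammer, R. Klein, and D.-T. Lee. \emph{Voronoi Diagrams and Delaunay Triangulations}. World Scientific, 2013.

\bibitem{Awe85} B. Awerbuch. Complexity of network synchronization. \emph{J. ACM} 32, 1985.

\bibitem{BNW22} A. Bernstein, D. Nanongkai, and C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. \emph{FOCS}, 2022.

\bibitem{BCKLPPSS23} J. van den Brand, L. Chen, R. Kyng, Y.~P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, and A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. \emph{FOCS}, 2023.

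\bibitem{CCCK24} S. Cabello, S.-W. Cheng, O. Cheong, and C. Knauer. Geometric matching and bottleneck problems. \emph{SoCG}, 2024. arXiv:2310.02637.

\bibitem{CKLPPS22} L. Chen, R. Kyng, Y.~P. Liu, R. Peng, M. Probst Gutenberg, and S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{FOCS}, 2022.

\bibitem{Cla87} K.~L. Clarkson. New applications of random sampling in computational geometry. \emph{Discrete Comput. Geom.} 2, 1987.

\bibitem{DILMV21} M. Dinitz, S. Im, T. Lavastida, B. Moseley, and S. Vassilvitskii. Faster matchings via learned duals. \emph{NeurIPS}, 2021. arXiv:2107.09770.

\bibitem{EIK01} A. Efrat, A. Itai, and M.~J. Katz. Geometry helps in bottleneck matching and related problems. \emph{Algorithmica} 31, 2001.

\bibitem{Fin24} J.~T. Fineman. Single-source shortest paths with negative real weights in $\tilde O(mn^{8/9})$ time. \emph{STOC}, 2024.

\bibitem{FNYSY20} S. Forster, D. Nanongkai, L. Yang, T. Saranurak, and S. Yingchareonthawornchai. Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms. \emph{SODA}, 2020.

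\bibitem{GT89} H.~N. Gabow and R.~E. Tarjan. Faster scaling algorithms for network problems. \emph{SIAM J. Comput.} 18, 1989.

\bibitem{GRS23} A.~G. Gattani, S. Raghvendra, and P. Shirzadian. A robust exact algorithm for the Euclidean bipartite matching problem. \emph{NeurIPS}, 2023.

\bibitem{GoT90} A.~V. Goldberg and R.~E. Tarjan. Finding minimum-cost circulations by successive approximation. \emph{Math. Oper. Res.} 15, 1990.

\bibitem{HLLZ26} I.~M. Hair, G.~Z. Li, J. Li, and J. Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346, 2026.

\bibitem{HW87} D. Haussler and E. Welzl. $\eps$-nets and simplex range queries. \emph{Discrete Comput. Geom.} 2, 1987.

\bibitem{KMRSS20} H. Kaplan, W. Mulzer, L. Roditty, P. Seiferth, and M. Sharir. Dynamic planar Voronoi diagrams for general distance functions and their algorithmic applications. \emph{Discrete Comput. Geom.} 64, 2020.

\bibitem{Kuhn55} H.~W. Kuhn. The Hungarian method for the assignment problem. \emph{Naval Res. Logist. Quart.} 2, 1955.

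\bibitem{LR21} N. Lahn and S. Raghvendra. An $\tilde O(n^{5/4})$ time $\eps$-approximation algorithm for RMS matching in a plane. \emph{SODA}, 2021. arXiv:2007.07720.

\bibitem{LT80} R.~J. Lipton and R.~E. Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.} 9, 1980.

\bibitem{MPX13} G.~L. Miller, R. Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. \emph{SPAA}, 2013.

\bibitem{PO26} S. Park and E. Oh. Exact subquadratic algorithm for many-to-many matching on planar point sets with integer coordinates. \emph{SWAT}, 2026. arXiv:2604.16921.

\bibitem{RSS25} S. Raghvendra, P. Shirzadian, and R. Sowle. Geometric bipartite matching based exact algorithms for server problems. \emph{SoCG}, 2025. arXiv:2504.06079.

\bibitem{SW19} T. Saranurak and D. Wang. Expander decomposition and pruning: Faster, stronger, and simpler. \emph{SODA}, 2019.

\bibitem{Sha13} R. Sharathkumar. A sub-quadratic algorithm for bipartite matching of planar points with bounded integer coordinates. \emph{SoCG}, 2013.

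\bibitem{SA12} R. Sharathkumar and P.~K. Agarwal. Algorithms for the transportation problem in geometric settings. \emph{SODA}, 2012.

\bibitem{SA12m} R. Sharathkumar and P.~K. Agarwal. A near-linear time $\eps$-approximation algorithm for geometric bipartite matching. \emph{STOC}, 2012.

\bibitem{Tar85} \'E. Tardos. A strongly polynomial minimum cost circulation algorithm. \emph{Combinatorica} 5, 1985.

\bibitem{Vai89} P.~M. Vaidya. Geometry helps in matching. \emph{SIAM J. Comput.} 18, 1989.

\end{thebibliography}

\end{document}
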